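\documentclass[smallextended]{svjour3}
\smartqed
\usepackage{amsmath,amssymb}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\eps}{\varepsilon}
\begin{document}

\title{How much more does the best polynomial approximation cost than Legendre projection?}
\author{Claude}
\date{Autonomous unpublished manuscript}
\titlerunning{The cost of the best polynomial approximation}
\institute{}
\maketitle

\begin{abstract}
Legendre and Chebyshev projections can be computed in nearly linear time. We prove that the same is true of best polynomial approximation in the maximum norm. Given a polynomial $f$ of degree $N$, a degree $n<N$ and a tolerance $\eps\in(0,1)$, a deterministic algorithm finds an approximation of degree at most $n$ whose maximum error is at most $1+\eps$ times the least possible, in $O(N\log^{15}(3N/\eps))$ arithmetic operations. The bound holds for every $f$, with no nondegeneracy assumption and no initial guess. Similar bounds hold for piecewise analytic functions, for functions of fractional smoothness, and for weighted approximation on several intervals or on finite sets, even when the classical bases are exponentially ill-conditioned there. Thus the extra accuracy of the best approximation costs at most a polylogarithmic factor in arithmetic.
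\end{abstract}

\section{Introduction}\label{sec:intro}
Best polynomial approximation in the maximum norm is one of the oldest problems of numerical analysis, and it is a standard tool in the design of digital filters (see, e.g., \cite{cheney,filip,parks,atap}). In spectral methods it is almost always replaced by an orthogonal projection, for three reasons: (i) projections are linear; (ii) they are often nearly as accurate; (iii) they can be computed by fast transforms. This paper is concerned with the last reason.

Let $\mathrm{\Omega}=[-1,1]$, let $\mathrm{\Pi}_n$ be the space of real polynomials of degree at most $n$, and let $P_k$ and $T_k$ be the Legendre and Chebyshev polynomials. The Legendre projection of $f\in C(\mathrm{\Omega})$ is
\[
\mathcal{P}_n(f)=\sum_{k=0}^n a_kP_k,\qquad a_k=\Big(k+\frac12\Big)\int_{-1}^1f(x)P_k(x)\,\mathrm{d}x .
\]
If $f$ is represented by a polynomial of degree $N$, for instance a Chebyshev interpolant, then $\mathcal{P}_n(f)$ is obtained in $N$ times a power of $\log N$ operations \cite{alpert,townsend}. The best approximation $\mathcal{B}_n(f)\in\mathrm{\Pi}_n$ is defined by
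\[
\|f-\mathcal{B}_n(f)\|_\infty=E_n(f):=\min_{p\in\mathrm{\Pi}_n}\|f-p\|_\infty .
\]

Wang \cite{wang} described the choice between $\mathcal{B}_n(f)$ and $\mathcal{P}_n(f)$ as a trade-off between accuracy and cost, and he analyzed the accuracy. The best approximation gains a factor of order $n^{1/2}$ for analytic functions. It gains a bounded factor for piecewise analytic functions and for model functions of fractional smoothness. Pointwise comparisons followed in \cite{wang2}. The other half of the trade-off is the question in our title. What is known about it falls into three groups.
\begin{itemize}
\item \emph{Exchange methods.} The Remez algorithm \cite{remez} converges linearly at a rate depending on $f$ and $n$ \cite[Chapter~3]{cheney}, and locally quadratically under smoothness and nondegeneracy assumptions \cite{veidinger}. Its barycentric implementations \cite{filip,pachon} use on the order of $n^2$ operations per iteration. We know of no bound on the number of iterations that is polynomial in $N$ and uniform in $f$.

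\item \emph{General convex optimization.} The problem is a semidefinite program \cite{nesterov}, and it becomes a linear program after discretization. Interior point methods need $O(N^{1/2}\log(N/\eps))$ Newton steps \cite{nn}, each costing $O(N^3)$ operations in the formulation of \cite{papp}. Even with an ideal fast solver for each step, this analysis gives $N^{3/2}$. Solvers for dense linear programs \cite{cls} take at least quadratic time. Sampling methods \cite{meyer} reduce the number of constraints but leave a dense problem with $n+1$ unknowns.

\item \emph{Sparse convex optimization.} Dong, Lee and Ye \cite{dly} gave a randomized algorithm of nearly linear cost for linear programs of small treewidth, and Gu and Song \cite{gusong} treated semidefinite programs. Polynomial approximation is not of this type as it stands, since every coefficient enters every constraint.
\end{itemize}
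A further difficulty appears on disconnected sets. For even $n$, the polynomial $T_{n/2}((8x^2-5)/3)$ is bounded by one on $[-1,-\frac12]\cup[\frac12,1]$, and its modulus at the origin exceeds $\frac12 3^{n/2}$. In the Legendre or Chebyshev basis, even a cost proportional to the logarithm of the condition number then loses a factor $n$.

We show that the best approximation nevertheless has nearly linear cost. For every $f\in\mathrm{\Pi}_N$, $n<N$ and $\eps\in(0,1)$, we compute $p\in\mathrm{\Pi}_n$ with
\begin{equation}\label{eq:intro}
\|f-p\|_\infty\le(1+\eps)E_n(f)\quad\text{in}\quad O\big(N\log^{15}(3N/\eps)\big)\ \text{operations}.
\end{equation}
This is optimal up to the logarithmic factor, because the input has $N+1$ coefficients. It is a special case of Theorem \ref{thm:main}, which covers weighted approximation on unions of intervals and points. To our knowledge no nearly linear bound was known, on an interval or on a general finite set. The result concerns the number of operations in exact real arithmetic. We have not optimized the exponent, and we make no claim about rounding errors or practical running times.

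The proof has three parts. A discrete equilibrium problem supplies interpolation nodes adapted to the set and the weight. In the Lagrange basis of these nodes, exponential sums turn the approximation problem into a chain of small semidefinite constraints, each coupled only to its neighbors. Both this chain and the equilibrium problem are solved by a deterministic multilevel barrier method, which we analyze from scratch.

Section \ref{sec:prelim} collects three classical observations. Section \ref{sec:chain} treats the multilevel method, and section \ref{sec:main} contains the choice of nodes and the main theorem. Singular functions and least absolute deviations are discussed in section \ref{sec:ext}, and section \ref{sec:concl} lists some open problems.

\section{Preliminary observations}\label{sec:prelim}
An \emph{operation} is an arithmetic operation, a comparison, or an evaluation of $\exp$, $\log$, $\cos$ or a square root. We use the following standard facts. For degrees and numbers of points at most $M$, expansion of a product of linear factors, multipoint evaluation and interpolation each take $O(M\log^2M)$ operations \cite[Chapter~10]{gathen}. So does conversion between the monomial, Chebyshev and Legendre bases \cite{bostan}. Implied constants are absolute unless stated otherwise.

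The first observation is that a polynomial of high degree is locally close to one of low degree. By the $r+1$ \emph{Chebyshev points} of an interval we mean the zeros of $T_{r+1}$, mapped affinely to that interval.

\begin{lemma}\label{lem:local}
Let $N\ge1$ and $g\in\mathrm{\Pi}_N$, and let $I=[\cos\frac{(k+1)\pi}N,\cos\frac{k\pi}N]$ with $0\le k<N$. On $I$, the interpolant of $g$ at the $r+1$ Chebyshev points of $I$ differs from $g$ by at most $10^3\,4^{-r}\|g\|_\infty$.
\end{lemma}
\begin{proof}
Assume $\|g\|_\infty=1$. For $z=\cos(\varphi+i\psi)$ with $\psi\ge0$, Bernstein's inequality gives $|g(z)|\le e^{N\psi}$. Let $x\in(-1,1)$. Applying the inequality $|a+\xi|\le a+\operatorname{Re}\xi+|\xi|^2/(2a)$ with $a=1\pm x$ and $\xi=\pm(z-x)$, we get
\[
\psi^2\le2\cosh\psi-2=|1+z|+|1-z|-2\le\frac{|z-x|^2}{1-x^2}.
\]
Take $x=\cos((k+\frac12)\pi/N)$, so that $|I|\le\pi\sqrt{1-x^2}/N$. The Bernstein ellipse of $I$ with parameter $4$ lies within distance $2|I|$ of $x$, and hence $|g|\le e^{2\pi}$ there. The $j$th Chebyshev coefficient of $g$ on $I$ is therefore at most $2e^{2\pi}4^{-j}$ \cite[Chapter~8]{atap}. The interpolant of each $T_j$ is zero or $\pm T_{j'}$ with $j'\le r$, so the error is at most $4e^{2\pi}\sum_{j>r}4^{-j}<10^3\,4^{-r}$. \qed
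\end{proof}

The second observation is that the Cauchy kernel and the logarithmic kernel are short sums of exponentials (see \cite{beylkin}). This underlies the fast multipole methods on the line in \cite{gimbutas,yarvin}.

\begin{lemma}\label{lem:exp}
There is an absolute constant $\gamma_0\in(0,1/e)$ with the following property. Let $0<\gamma\le\gamma_0$, $\lambda=\log(1/\gamma)$ and $h=1/\lambda$. Let $s_\alpha=e^{\alpha h}$ for the integers $\alpha\in[-3\lambda^2,4\lambda^2]$, and put $\kappa(x)=h\sum_\alpha e^{-s_\alpha|x|}$. Then, for $\gamma\le x\le1$,
\begin{equation}\label{eq:exp}
\Big|\frac1x-h\sum_\alpha s_\alpha e^{-s_\alpha x}\Big|\le\gamma,\qquad
\Big|\log\frac1x-\kappa(x)+\kappa(1)\Big|\le\gamma .
\end{equation}
Moreover, $\kappa(0)\le8\lambda$ and $h\sum_\alpha s_\alpha\le2\gamma^{-4}$.
\end{lemma}
\begin{proof}
Poisson's summation formula gives
\[
h\sum_{\alpha\in\mathbb{Z}}s_\alpha e^{-s_\alpha x}=\sum_{m\in\mathbb{Z}}\mathrm{\Gamma}(1-2\pi im\lambda)\,x^{2\pi im\lambda-1}.
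\]
Since $|\mathrm{\Gamma}(1+iy)|=O(e^{-|y|})$, the right side is $1/x+O(\gamma^5)$. The terms with $s_\alpha<\gamma^3$ contribute $O(\gamma^3)$ to the left side. Those with $s_\alpha>\gamma^{-4}$ contribute $O(\gamma^2)$, because $se^{-sx}\le2/(x^2s)$. This proves the first inequality for small $\gamma_0$, and integration over $[x,1]$ gives the second. The last two bounds follow by counting terms and summing a geometric series. \qed
\end{proof}

The third observation is that nonnegativity of a polynomial is a linear matrix inequality (see, e.g., \cite{nesterov}). We write $A\succeq0$ when $A$ is positive semidefinite. Given $P\in\mathrm{\Pi}_r$ and a symmetric matrix $G=(G_{ab})_{a,b=1}^r$, there is exactly one way to border $G$ symmetrically by a row and column of index $0$ so that
\[
P=\sum_{a,b=0}^rG_{ab}T_{|a-b|}.
\]
Denote the bordered matrix by $\mathcal{G}(P,G)$. It is linear in $(P,G)$, and its trace is the constant Chebyshev coefficient of $P$.

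\begin{lemma}\label{lem:gram}
We have $P\ge0$ on $\mathrm{\Omega}$ if and only if $\mathcal{G}(P,G)\succeq0$ for some $G$. The entries of any such $G$ are bounded by $\|P\|_\infty$.
\end{lemma}
\begin{proof}
We have $P(\cos\varphi)=\sum_{a,b}G_{ab}e^{i(a-b)\varphi}$, which is nonnegative if the bordered matrix is semidefinite. Conversely, if $P\ge0$, the Fej\'er--Riesz theorem gives $P(\cos\varphi)=|\sum_{a=0}^r\rho_ae^{ia\varphi}|^2$ with real $\rho_a$, and we take $G_{ab}=\rho_a\rho_b$. The entries of a semidefinite matrix are bounded by its trace. \qed
\end{proof}

\section{Nearly linear cost for chain programs}\label{sec:chain}
We first define the optimization problems to which everything will be reduced.

\begin{definition}\label{def:chain}
A \emph{chain program} of length $M$, width $Q$ and range $R\ge2$ has unknowns $z=(z_0,\dots,z_M)$ with $z_k\in\R^Q$. It asks to minimize $c^Tz$ subject to
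\[
A_k(z_{k-1},z_k)\succeq0\quad(1\le k\le M),\qquad\|z\|_\infty\le R .
\]
Here each $A_k$ is an affine function whose values are symmetric matrices of order at most $Q$, and all coefficients of $c$ and of the $A_k$ have modulus at most $R$. The data include a point $z^0$ with $\|z^0\|_\infty\le R/2$ and $A_k(z^0_{k-1},z^0_k)\succeq R^{-1}I$ for all $k$. The minimum value is denoted by $\mathrm{OPT}$.
\end{definition}

Several inequalities in $(z_{k-1},z_k)$ can be combined into one block diagonal $A_k$, and some coordinates may be unused. In this section we append the bounds $-R\le z_{k-1},z_k\le R$ to $A_k$ as diagonal entries. Then $A_k$ has order at most $5Q$, and its linear part is injective. A point is \emph{strictly feasible} if every $A_k$ is positive definite there. For $t>0$ define
\[
F_t(z)=t\,c^Tz-\sum_{k=1}^M\log\det A_k(z_{k-1},z_k).
\]
This function is bounded below on the strictly feasible set. We shall decrease it by operations that each touch only $O(\log M)$ blocks.

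\subsection{A multilevel quadratic model}
Fix $t$, and form a binary tree with root $[0,M]$. A node $u=[a,b]$ with $b>a+1$ is \emph{inner}. It has the children $u'=[a,m]$ and $u''=[m,b]$, where $m=\lfloor(a+b)/2\rfloor$. A path starting at the root has at most $D=\lceil\log_2M\rceil+1$ nodes. Put $y_u=y_u(z)=(z_a,z_b)$. For a leaf $u=[k-1,k]$ write $A_u=A_k$ and $\phi_u=-\log\det A_u$, and split the objective as $c^Tz=\sum_{u\text{ leaf}}c_u^Ty_u$.

Each node carries a \emph{center} $\bar y_u\in\R^{2Q}$, with $A_u(\bar y_u)$ positive definite if $u$ is a leaf. Its \emph{displacement} is $d_u=y_u-\bar y_u$. From the centers we build, from the leaves upward, a quadratic function $q_u$ on $\R^{2Q}$ with positive definite quadratic part $\|\cdot\|_u^2$.

For a leaf $u$ and $d\in\R^{2Q}$, put $\bar A=A_u(\bar y_u)$ and $\hat d=\bar A^{-1/2}A_u(\bar y_u+d)\bar A^{-1/2}-I$, which is linear in $d$. With $\|\cdot\|_F$ the Frobenius norm, set
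\[
\|d\|_u^2=2\|\hat d\|_F^2,\qquad q_u(\bar y_u+d)=t\,c_u^T(\bar y_u+d)+\phi_u(\bar y_u)-\tr\hat d+\|d\|_u^2 .
\]
Since $-\log(1+x)\le-x+x^2$ for $|x|\le\frac12$, the condition $\|d_u\|_u\le\frac12$ implies that $A_u(y_u)$ is positive definite and
\begin{equation}\label{eq:major}
q_u(y_u)\ge t\,c_u^Ty_u+\phi_u(y_u)+\tfrac12\|d_u\|_u^2 .
\end{equation}

For an inner node $u$, complete the square in $z_m$:
\begin{equation}\label{eq:square}
q_{u'}(y_{u'})+q_{u''}(y_{u''})=q_u^0(y_u)+|e_u|_u^2,\qquad e_u=z_m-\zeta_u(y_u).
\end{equation}
Here $\zeta_u$ is affine, $q^0_u$ is quadratic with positive definite quadratic part, and $|e|_u^2=\|(0,e)\|_{u'}^2+\|(e,0)\|_{u''}^2$. Define $\|\cdot\|_u^2$ to be $1+1/D$ times the quadratic part of $q_u^0$, and set
\[
q_u(y)=q_u^0(y)+\frac{\|y-\bar y_u\|_u^2}{D+1}.
\]
The quadratic part of $q_u$ is then $\|\cdot\|_u^2$. The added term will pay for updates at $u$. Let $\dot e_u$ be the linear part of the affine map $z\mapsto e_u$. The quadratic parts of \eqref{eq:square} give, for every vector $\xi=(\xi_0,\dots,\xi_M)$,
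\begin{equation}\label{eq:pyth}
\|y_{u'}(\xi)\|_{u'}^2+\|y_{u''}(\xi)\|_{u''}^2=\frac{D}{D+1}\|y_u(\xi)\|_u^2+|\dot e_u(\xi)|_u^2 .
\end{equation}

Finally, introduce one more index $*$, with $e_*=y_{\rm root}-\operatorname{argmin}q_{\rm root}$ and $|\cdot|_*=\|\cdot\|_{\rm root}$. Our model of $F_t$ is
\begin{equation}\label{eq:model1}
\mathrm{\Psi}(z)=\sum_{u\text{ leaf}}q_u(y_u)+\frac1{D+1}\sum_{u\text{ inner}}\|d_u\|_u^2 .
\end{equation}
Summing \eqref{eq:square} over the inner nodes gives a second expression,
\begin{equation}\label{eq:model2}
\mathrm{\Psi}(z)=\min q_{\rm root}+|e_*|_*^2+\sum_{u\text{ inner}}|e_u|_u^2 .
\end{equation}

The vectors $e_*$ and $e_u$ are affine coordinates for $z$, and the current point is stored only in this form. Indeed, $e_*$ determines $y_{\rm root}$, and $y_u$ and $e_u$ determine $y_{u'}$ and $y_{u''}$.

To monitor the displacements we use \emph{offsets} $b_v$. For the root, $b_v=d_v$. For a child $v$ of $u$, let $b_v$ be the value that $d_v$ would take if $y_u$ were replaced by $\bar y_u$ with $e_u$ unchanged. It depends only on data stored at $u$ and $v$. Applying \eqref{eq:pyth} with $\dot e_u(\xi)=0$ shows that
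\begin{equation}\label{eq:offset}
\|d_v-b_v\|_v\le\|d_u\|_u .
\end{equation}

\subsection{The algorithm and its cost}
Put $\delta=1/(15D)$. A \emph{stage} starts from a strictly feasible $z$, sets $\bar y_u=y_u(z)$ for all $u$, builds the model, and repeats the following.
\begin{enumerate}
\item \emph{Refresh.} If $\|b_u\|_u>\delta$ for some node $u$, set $\bar y_v=y_v(z)$ for all $v$ on the path from the root to $u$, including both ends. Recompute the model, and recompute the coordinates so that $z$ is unchanged.
\item \emph{Move.} Otherwise, if $|e_u|_u>\delta$ for some inner node $u$ or for $u=*$, replace $e_u$ by $(1-\delta/|e_u|_u)e_u$.
\item \emph{Stop.} Otherwise, return $z$.
\end{enumerate}

\begin{lemma}\label{lem:stage}
A stage started at $z^{\rm in}$ stops at a strictly feasible point $z^{\rm out}$. It makes $O(D^3(F_t(z^{\rm in})-F_t(z^{\rm out})))$ refreshes and moves, each costing $O(Q^3(Q+D))$ operations. Starting and ending the stage cost $O(MQ^4)$ operations.
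\end{lemma}
\begin{proof}
The function $q_v$ depends only on the centers in the subtree of $v$. Hence a refresh leaves $q_v$, $\|\cdot\|_v$ and $d_v$ unchanged off the path, and it makes $d_v=0$ on the path.

We claim that $\|d_v\|_v\le(D+1)\delta<\frac12$ for all $v$ at all times. This holds initially and is preserved by a refresh. Before a move all offsets have norm at most $\delta$, so \eqref{eq:offset} gives
\begin{equation}\label{eq:disp}
\|d_v\|_v\le D\delta\quad\text{for all }v .
\end{equation}
A move at $u$ changes $d_v$ only for the nodes $v$ below $u$, where all nodes count as below $*$. By \eqref{eq:pyth}, applied successively down the tree, each change has norm at most $\delta$. This proves the claim, and in particular $z$ stays strictly feasible.

By \eqref{eq:major} and \eqref{eq:model1}, we can write
\[
\mathrm{\Psi}(z)=F_t(z)+\sum_v\pi_v,\qquad\pi_v\ge\frac{\|d_v\|_v^2}{D+1},
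\]
where $\pi_v$ is $q_v(y_v)-tc_v^Ty_v-\phi_v(y_v)$ for a leaf and $\|d_v\|_v^2/(D+1)$ for an inner node. A refresh sets $\pi_v=0$ on the path and leaves the other $\pi_v$ unchanged. By \eqref{eq:offset}, the norms of the displacements of $u$ and of its parent, if there is one, add up to more than $\delta$. So a refresh lowers $\mathrm{\Psi}(z)$ by at least $\delta^2/(2D+2)$. By \eqref{eq:model2}, a move lowers it by at least $\delta^2$. Initially $\mathrm{\Psi}(z)=F_t(z^{\rm in})$, and always $\mathrm{\Psi}(z)\ge F_t(z)$. This proves termination and the bound on the number of steps.

It remains to count operations. We store $\bar y_u$, $\zeta_u$, $e_u$, $b_u$ and $q_u$, the last up to an additive constant. We also keep doubly linked lists of the indices that qualify for a refresh or a move. A move changes one coordinate vector and at most two offsets. A refresh descends the path to find the $y_v$ of its nodes and their children. It then recomputes $q_v$, $\zeta_v$ and $e_v$ along the path, as well as $e_*$ and the offsets of the root and of the children of these nodes. No other stored quantity changes. An inner node costs $O(Q^3)$ operations. A leaf costs $O(Q^4)$, for the traces $\tr(\bar A^{-1}\partial_iA_u\,\bar A^{-1}\partial_jA_u)$. Building the model and recovering $z$ each require one traversal of the tree. \qed
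\end{proof}

The point returned need not be close to the minimizer of $F_t$ in the norm used in the usual theory of barrier methods. It still has the same order of accuracy.

\begin{lemma}\label{lem:gap}
The point $z$ returned by a stage satisfies $c^Tz-\mathrm{OPT}\le15MQ/t$.
\end{lemma}
\begin{proof}
Let $z^\star$ be optimal and let $\xi=z^\star-z$. Put $a_v=\|y_v(\xi)\|_v$, and let $a$ be the sum of $a_v$ over all leaves. By \eqref{eq:pyth}, induction, and $(1+1/D)^D<4$, every inner node $u$ satisfies
\[
\max\{a_u,|\dot e_u(\xi)|_u\}\le2\sum_{\text{leaves }v\subset u}a_v .
\]
Also $|\dot e_*(\xi)|_*=a_{\rm root}\le2a$. Each leaf lies below at most $D-1$ inner nodes. At termination $|e_u|_u\le\delta$ for all $u$, so differentiating \eqref{eq:model2} gives
\[
|\mathrm{\Psi}'(z)\xi|\le4D\delta a .
\]
For a leaf $v$, let $\hat\xi_v$ be the matrix $\hat d$ associated with $d=y_v(\xi)$. Differentiating \eqref{eq:model1} gives
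\begin{align*}
\mathrm{\Psi}'(z)\xi={}&t\,c^T\xi-\sum_{v\text{ leaf}}\tr\hat\xi_v+2\sum_{v\text{ leaf}}\langle d_v,y_v(\xi)\rangle_v\\
&+\frac2{D+1}\sum_{u\text{ inner}}\langle d_u,y_u(\xi)\rangle_u .
\end{align*}
The bound \eqref{eq:disp} holds at termination, so the last two terms have moduli at most $2D\delta a$ and $4D\delta a$. Since $a_v=\sqrt2\|\hat\xi_v\|_F$ and $10\sqrt2D\delta<1$, we obtain
\[
t(c^Tz-c^Tz^\star)\le10D\delta a-\sum_{v\text{ leaf}}\tr\hat\xi_v\le\sum_{v\text{ leaf}}\big(\|\hat\xi_v\|_F-\tr\hat\xi_v\big).
\]
Now $\hat\xi_v=Z^\star-Z$, where $Z^\star=\bar A^{-1/2}A_v(y_v(z^\star))\bar A^{-1/2}\succeq0$ and $Z=I+\hat d_v$ satisfies $0\preceq Z\preceq\frac32I$. The Frobenius norm of a semidefinite matrix is at most its trace. Each of the $M$ summands is therefore at most $2\tr Z\le15Q$. \qed
\end{proof}

The two lemmas give the main result of this section.

\begin{theorem}\label{thm:chain}
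For $0<\eps<1$, a feasible point of a chain program with $c^Tz\le\mathrm{OPT}+\eps$ can be computed deterministically in
\[
O\big(MQ^4(Q+D)D^3\log(MQR/\eps)\big)
\]
operations, where $D=\lceil\log_2M\rceil+1$.
\end{theorem}
\begin{proof}
Start from $z^0$ with $t=1/((M+1)QR^2)$. Run one stage, double $t$, and repeat until a stage with $15MQ/t\le\eps$ has been completed. There are $O(\log(MQR/\eps))$ stages, and Lemma \ref{lem:gap} gives the accuracy.

To bound the total decrease within the stages, follow the quantity $F_t(z)-t\,\mathrm{OPT}$. Initially it is at most $2+5MQ\log R$. It is never below $-5MQ\log(15Q^2R^2)$, since $A_k\preceq15Q^2R^2I$ at feasible points. Doubling $t$ raises it by at most $15MQ$, by Lemma \ref{lem:gap}. The decreases of $F_t$ in all stages thus add up to $O(MQ\log(MQR/\eps))$, and Lemma \ref{lem:stage} gives the cost. \qed
\end{proof}

\begin{remark}
Nearly linear cost for programs of this sparsity was first obtained in \cite{dly,gusong}, by randomized methods that follow a robust central path and have a better dependence on the width. Theorem \ref{thm:chain} provides a deterministic and self-contained alternative. The elimination \eqref{eq:square} is block cyclic reduction \cite{buzbee}. Making nearly linearly many cheap steps, each paid for by a decrease of a barrier potential, is an idea from the flow algorithm of Chen et al.\ \cite{chen}.
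\end{remark}

\section{Nearly linear cost of $\mathcal{B}_n(f)$}\label{sec:main}
We apply Theorem \ref{thm:chain} twice: first to find a good basis, and then to find the approximation.

\subsection{Interpolation nodes for arbitrary points and weights}
Let $0\le x_1<\dots<x_M\le1$, let $w_i\in[1/W,1]$ be weights, and assume $M\ge n+2$. For a set $S$ of $n+1$ indices, let $\ell_j$, $j\in S$, be the Lagrange polynomials of the nodes $\{x_j\}_{j\in S}$, and put
\begin{equation}\label{eq:B}
B_{ij}=\frac{w_i\ell_j(x_i)}{w_j},\qquad1\le i\le M,\quad j\in S .
\end{equation}
The matrix $B$ maps the weighted values of $p\in\mathrm{\Pi}_n$ at the nodes to its weighted values at all points. Its largest absolute row sum $\|B\|_\infty$ is the weighted Lebesgue constant. We choose $S$ by solving and rounding a discrete version of the constrained equilibrium problem of Rakhmanov \cite{rakhmanov} and Dragnev and Saff \cite{dragnev}. Rounding a measure at its quantiles is a standard device in weighted approximation \cite{totik}.

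\begin{lemma}\label{lem:nodes}
Suppose that $0<\gamma\le\min\{\gamma_0,1/M\}$ and $x_{i+1}-x_i\ge\gamma$ for all $i$. Then a set $S$ with $\|B\|_\infty\le\gamma^{-37}$ can be computed in $O(M\log^{14}(\gamma^{-1}\log(eW)))$ operations.
\end{lemma}
\begin{proof}
Use the notation of Lemma \ref{lem:exp}. Put $m=n+1$ and $V_i=\log(1/w_i)$. On the set of $\mu\in[0,1]^M$ with $\sum_i\mu_i=m$, consider the energy and its gradient,
\begin{align*}
\mathcal{E}(\mu)&=\frac12\sum_{i,j}\kappa(x_i-x_j)\mu_i\mu_j+\sum_iV_i\mu_i,\\
U_\mu(i)&=\sum_j\kappa(x_i-x_j)\mu_j+V_i .
\end{align*}

\emph{Minimizing the energy.} Let $\theta_{\alpha,i}=e^{-s_\alpha(x_i-x_{i-1})}$ for $2\le i\le M$, and let $\theta_{\alpha,1}=\theta_{\alpha,M+1}=0$. If $\sigma_{\alpha,i}=\theta_{\alpha,i}\sigma_{\alpha,i-1}+\mu_i$, then summing $\sigma_{\alpha,i}^2-\theta_{\alpha,i}^2\sigma_{\alpha,i-1}^2$ over $i$ gives
\[
\sum_{i,j}e^{-s_\alpha|x_i-x_j|}\mu_i\mu_j=\sum_i(1-\theta_{\alpha,i+1}^2)\sigma_{\alpha,i}^2 .
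\]
Write $\mu_i=m_i-m_{i-1}$, with the constants $m_0=0$ and $m_M=m$. In the unknowns $z_i=(m_i,(\sigma_{\alpha,i})_\alpha,(\rho_{\alpha,i})_\alpha)$, minimize
\[
\frac h2\sum_{\alpha,i}(1-\theta_{\alpha,i+1}^2)\rho_{\alpha,i}+\sum_iV_i\mu_i
\]
subject to
\[
0\le\mu_i\le1,\qquad\sigma_{\alpha,i}\ge\theta_{\alpha,i}\sigma_{\alpha,i-1}+\mu_i,\qquad
\begin{pmatrix}\rho_{\alpha,i}&\sigma_{\alpha,i}\\\sigma_{\alpha,i}&1\end{pmatrix}\succeq0 .
\]
Since $\mu\ge0$, the objective is at least $\mathcal{E}(\mu)$ at every feasible point. Equality holds when the recurrences are exact and $\rho_{\alpha,i}=\sigma_{\alpha,i}^2$, and then $\sigma_{\alpha,i}\le M$. This is a chain program of width $O(\lambda^2)$ and range $20M^2+\log W$, with the starting point $m_i=im/M$, $\sigma_{\alpha,i}=2i$, $\rho_{\alpha,i}=9M^2$.

Let $\beta=1/(4M)$. Within the stated cost, Theorem \ref{thm:chain} gives $\mu$ with $\mathcal{E}(\mu)\le\min\mathcal{E}+\beta$. Suppose that $i\ne j$, $\mu_j\ge\beta$ and $\mu_i\le1-\beta$. Moving the mass $\beta$ from $j$ to $i$ changes the energy by at least $-\beta$, and by at most $\beta(U_\mu(i)-U_\mu(j))+\beta^2\kappa(0)$. Hence
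\begin{equation}\label{eq:kkt}
U_\mu(j)\le U_\mu(i)+1+\kappa(0).
\end{equation}

\emph{Rounding.} Replace the entries of $\mu$ below $\beta$ by $0$, and those above $1-\beta$ by $1$. The new partial sums $m_i'$ satisfy $|m_i'-m_i|\le\frac14$. Let
\[
S=\big\{i:\ \lfloor m_i'+\tfrac12\rfloor>\lfloor m_{i-1}'+\tfrac12\rfloor\big\},
\]
and let $\chi$ be its indicator vector. Then $|S|=m$. Also $\mu_j\ge\beta$ for $j\in S$ and $\mu_i\le1-\beta$ for $i\notin S$, so \eqref{eq:kkt} applies to all such pairs. The partial sums of $\chi-\mu$ have modulus at most $\frac34$, and the last one is zero. The function $\kappa$ has total variation at most $2\kappa(0)$, so summation by parts gives $|U_\chi(i)-U_\mu(i)|\le\frac32\kappa(0)$ for every $i$.

Finally, put $U(i)=V_i-\sum_{l\in S\setminus\{i\}}\log|x_i-x_l|$. For $j\in S$ and $i\notin S$, the second bound in \eqref{eq:exp}, together with $m\gamma\le1$ and $\kappa(0)\ge\kappa(1)$, gives
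\[
U(j)\le U_\chi(j)-m\kappa(1)+1,\qquad U(i)\ge U_\chi(i)-m\kappa(1)-1 .
\]
Therefore $U(j)-U(i)\le3+4\kappa(0)\le35\lambda$, and
\[
|B_{ij}|=\frac{e^{U(j)-U(i)}}{|x_i-x_j|}\le\gamma^{-36}.
\]
The rows of $B$ indexed by $S$ are unit vectors, and every row has $m\le1/\gamma$ entries. The lemma follows. \qed
\end{proof}

\subsection{Weighted approximation on intervals and points}
Let $\mathrm{\Omega}_1,\dots,\mathrm{\Omega}_J$ be compact intervals with disjoint interiors, listed from left to right. We call them \emph{bands}. A band may be a single point, in which case it must be disjoint from the other bands. On $\mathrm{\Omega}_j$ we are given a weight $\omega_j>0$ and a polynomial $f_j$, which is a constant if the band is a point. Define
\[
\|f-p\|_\omega=\max_j\ \omega_j\max_{x\in\mathrm{\Omega}_j}|f_j(x)-p(x)|,\qquad E=\min_{p\in\mathrm{\Pi}_n}\|f-p\|_\omega .
\]
Let $N_j=1$ if $\mathrm{\Omega}_j$ is a point, and $N_j=\max\{n,\deg f_j,1\}$ otherwise. The \emph{size} of the problem is $N=\sum_jN_j$. Let $\mathrm{\Delta}$ be the ratio of the largest to the smallest distance between distinct endpoints of bands, and let $W=\max_j\omega_j/\min_j\omega_j$.

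\begin{theorem}\label{thm:main}
Assume that the union of the bands contains at least $n+2$ points, and let $0<\eps<1$. A deterministic algorithm computes a polynomial $p\in\mathrm{\Pi}_n$ and a number $\tau$ with
\[
\|f-p\|_\omega\le(1+\eps)E,\qquad|\tau-E|\le\eps E
\]
in $O(NL^{15})$ operations, where $L=\log\big(3N\mathrm{\Delta}\log(eW)/\eps\big)$. Polynomials may be given and returned in the monomial, Chebyshev or Legendre basis.
\end{theorem}
\begin{proof}
After scaling, the bands have convex hull $[0,1]$ and $\max_j\omega_j=1$. Put $\eta=\eps/10$ and $r=\lceil\log_4(10^3/\eta)\rceil$.

\emph{Step 1: reduction to a grid.} Divide each band of positive length into $N_j$ cells as in Lemma \ref{lem:local}, and place $r+1$ Chebyshev points in each cell. A band that is a point counts as one cell with one grid point. We obtain cells $I_1,\dots,I_N$ and grid points $x_1<\dots<x_M$, with $n+2\le M\le(r+1)N$. Consecutive grid points are at least $1/(4\mathrm{\Delta}N^2(r+1)^2)$ apart. Let $X_k$ be the set of indices of the grid points in $I_k$, and let $w_i$ be the weight of the band containing $x_i$.

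For $e\in\R^M$, let $\I_ke\in\mathrm{\Pi}_r$ interpolate the entries $e_i$, $i\in X_k$, after $I_k$ has been mapped onto $[-1,1]$. For a one-point cell, $\I_ke$ is constant. Put $\|e\|_\I=\max_k\|\I_ke\|_\infty$. The Chebyshev coefficients of $\I_ke$ are bounded by $2\|e\|_\infty$, and the constant one by $\|e\|_\infty$. Hence
\begin{equation}\label{eq:norms}
\|e\|_\infty\le\|e\|_\I\le(2r+1)\|e\|_\infty .
\end{equation}
For $p\in\mathrm{\Pi}_n$ let $e(p)_i=w_i(f(x_i)-p(x_i))$. Applying Lemma \ref{lem:local} to $f_j-p$ on each band gives
\begin{equation}\label{eq:equiv}
(1-\eta)\|f-p\|_\omega\le\|e(p)\|_\I\le(1+\eta)\|f-p\|_\omega .
\end{equation}
It therefore suffices to approximate $E'=\min_p\|e(p)\|_\I$.

\emph{Step 2: change of basis.} Lemma \ref{lem:nodes} gives a set $S$ and a known bound $\mathrm{\Lambda}\ge\|B\|_\infty$ with $\log\mathrm{\Lambda}=O(L)$, in $O(NL^{15})$ operations. Let $p_0$ interpolate $f$ at the nodes, and let $g=e(p_0)$. If $g=0$, then $E=0$ by \eqref{eq:equiv}, and we return $p_0$ and $\tau=0$. Otherwise we rescale $f$ so that $\|g\|_\infty=1$. Every $p\in\mathrm{\Pi}_n$ has the form
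\[
p=p_0+\sum_{j\in S}\frac{v_j}{w_j}\ell_j,\qquad\text{and then}\quad e(p)=g-Bv .
\]
On $S$ we have $g_j=0$ and $e(p)_j=-v_j$. Thus $1=\|g\|_\infty\le(1+\mathrm{\Lambda})\|e(p)\|_\infty$. With \eqref{eq:norms}, this shows that any minimizer $v^\star$ satisfies
\begin{equation}\label{eq:apriori}
\frac1{1+\mathrm{\Lambda}}\le E'\le2r+1,\qquad\|v^\star\|_\infty\le2r+1 .
\end{equation}

Let $\varpi(x)=\prod_{j\in S}(x-x_j)$. For $i\notin S$, formula \eqref{eq:B} reads
\[
B_{ij}=\frac{u_i\beta_j}{x_i-x_j},\qquad u_i=Cw_i\varpi(x_i),\qquad\beta_j=\frac1{Cw_j\varpi'(x_j)},
\]
where we choose $C>0$ so that $\max_j|\beta_j|=1$. Then $|u_i|\le\mathrm{\Lambda}$, because $|x_i-x_j|\le1$. The polynomial $p_0$ and all the numbers $g_i$, $u_i$, $\beta_j$ are computed in $O(M\log^2M)$ operations.

\emph{Step 3: the chain program.} Put $\delta=\eta/(1+\mathrm{\Lambda})$, so that $\delta\le\eta E'$. Apply Lemma \ref{lem:exp} with the largest $\gamma\le\gamma_0$ that does not exceed the smallest grid spacing and satisfies
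\begin{equation}\label{eq:gamma}
(2r+1)(2r+5)\mathrm{\Lambda}M\gamma\le\delta .
\end{equation}
Then $\log(1/\gamma)=O(L)$. Choose $a_0\le\dots\le a_N$ in $[0,1]$ with $I_k\subset[a_{k-1},a_k]$. Put $S_k=S\cap X_k$ and $\theta_{\alpha,k}=e^{-s_\alpha(a_k-a_{k-1})}$.

The block $z_k$ consists of the values $v_j$ for $j\in S_k$, the numbers $\sigma^\pm_{\alpha,k}$ and $\tau_k$, and two symmetric matrices $G_k^\pm$ of order $r$. We fix $\sigma^+_{\alpha,0}=\sigma^-_{\alpha,N}=0$. For $i\in S_k$ put $b_i=v_i$, and for $i\in X_k\setminus S$ put
\[
b_i=\sum_{j\in S_k}B_{ij}v_j+u_ih\sum_\alpha s_\alpha\Big(e^{-s_\alpha(x_i-a_{k-1})}\sigma^+_{\alpha,k-1}-e^{-s_\alpha(a_k-x_i)}\sigma^-_{\alpha,k}\Big).
\]
We minimize $\tau_N$ subject to the following constraints, for $1\le k\le N$ and all $\alpha$:
\begin{align}
&\Big|\sigma^+_{\alpha,k}-\theta_{\alpha,k}\sigma^+_{\alpha,k-1}-\sum_{j\in S_k}e^{-s_\alpha(a_k-x_j)}\beta_jv_j\Big|\le\gamma^5,\label{eq:c1}\\
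&\Big|\sigma^-_{\alpha,k-1}-\theta_{\alpha,k}\sigma^-_{\alpha,k}-\sum_{j\in S_k}e^{-s_\alpha(x_j-a_{k-1})}\beta_jv_j\Big|\le\gamma^5,\label{eq:c2}\\
&|v_j|\le2r+1\quad(j\in S_k),\label{eq:c3}\\
&\tau_{k-1}\le\tau_k,\qquad\mathcal{G}\big(\tau_k\pm\I_k(g-b),\,G_k^\pm\big)\succeq0 .\label{eq:c4}
\end{align}
The constraints with index $k$ involve only $z_{k-1}$ and $z_k$, and the width is $O(L^2)$.

As starting point take $v=0$, $\sigma^\pm=0$, $\tau_k=3(r+1)^2+k$ and $G_k^\pm=\tau_kI/(r+1)$. The matrices in \eqref{eq:c4} then differ from $\tau_kI/(r+1)$ by a matrix of norm at most $2(r+1)$, so they are $\succeq I$. Every scalar inequality holds with slack at least $\gamma^5$. All coefficients are bounded by a fixed power of $1/\gamma$. So we have a chain program of range $R=\gamma^{-C_0}$, for a sufficiently large absolute constant $C_0$.

\emph{Step 4: accuracy.} Suppose first that the left sides of \eqref{eq:c1} and \eqref{eq:c2} vanish. Then $\sigma^+_{\alpha,k}$ is the sum of $e^{-s_\alpha(a_k-x_j)}\beta_jv_j$ over the nodes in cells $1,\dots,k$. Likewise, $\sigma^-_{\alpha,k}$ is the sum of $e^{-s_\alpha(x_j-a_k)}\beta_jv_j$ over the remaining nodes. Thus $b_i$ is obtained from $(Bv)_i$ by replacing $1/|x_i-x_j|$ with its exponential sum for all nodes outside the cell of $x_i$. By \eqref{eq:exp} and \eqref{eq:c3}, this causes an error of at most $(2r+1)\mathrm{\Lambda}M\gamma$.

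At a general feasible point, each $\sigma^\pm_{\alpha,k}$ differs from these exact sums by at most $M\gamma^5$, since $0<\theta_{\alpha,k}\le1$. As $h\sum_\alpha s_\alpha\le2\gamma^{-4}$, this adds at most $4\mathrm{\Lambda}M\gamma$ to the error in $b_i$. By \eqref{eq:norms} and \eqref{eq:gamma}, the constraints \eqref{eq:c1}--\eqref{eq:c3} therefore imply
\begin{equation}\label{eq:berr}
\|b-Bv\|_\I\le\delta .
\end{equation}
By Lemma \ref{lem:gram}, every feasible point has $\|g-b\|_\I\le\tau_N$, and hence
\begin{equation}\label{eq:upper}
E'\le\|g-Bv\|_\I\le\tau_N+\delta .
\end{equation}

Conversely, take $v=v^\star$, exact recurrences, and $\tau_k=E'+\delta$ for all $k$. By \eqref{eq:apriori}, \eqref{eq:berr} and Lemma \ref{lem:gram}, matrices $G_k^\pm$ can be chosen to complete this to a feasible point. Its coordinates are $O(Mr)$, and so they lie within the range $R$. Hence $\mathrm{OPT}\le E'+\delta$.

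Theorem \ref{thm:chain} now gives, in $O(NL^{14})$ operations, a feasible point with $\tau_N\le E'+2\delta$. Let $p$ be the polynomial corresponding to its $v$. By \eqref{eq:upper}, we have $\|e(p)\|_\I\le(1+3\eta)E'$ and $|\tau_N-E'|\le2\eta E'$. Then \eqref{eq:equiv} yields
\[
\|f-p\|_\omega\le\frac{(1+3\eta)(1+\eta)}{1-\eta}E\le(1+\eps)E,\qquad|\tau_N-E|\le\eps E .
\]
The coefficients of $p$ are found by fast interpolation, and we undo the scalings. \qed
\end{proof}

\begin{remark}
With the single band $[-1,1]$ we have $\mathrm{\Delta}=W=1$, and we obtain \eqref{eq:intro}. A fixed number of bands with constant $f_j$ is the linear-phase filter design problem of Parks and McClellan \cite{parks}, written in the variable $x=\cos\theta$. Here the cost is nearly linear in $n$, with no constraint imposed in the transition bands. If all bands are points, we obtain weighted discrete minimax approximation at a cost nearly linear in the number of points. The weights enter the cost only through $\log\log(eW)$.
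\end{remark}

\begin{remark}
Theorem \ref{thm:main} controls the size of the error. The strong unicity inequality $\|f-p\|_\infty\ge E_n(f)+c_{f,n}\|p-\mathcal{B}_n(f)\|_\infty$, with $c_{f,n}>0$ \cite[Chapter~3]{cheney}, converts this into the bound $\|p-\mathcal{B}_n(f)\|_\infty\le\eps E_n(f)/c_{f,n}$. So the constant $c_{f,n}$ affects the cost of approximating $\mathcal{B}_n(f)$ itself only through its logarithm.
\end{remark}

\section{Extension}\label{sec:ext}
We now turn to functions that are not polynomials, and to another norm.

\subsection{Functions with singularities}
Let $f\in C(\mathrm{\Omega})$, and suppose that a projection or interpolant $\tilde f\in\mathrm{\Pi}_N$ satisfies $\|f-\tilde f\|_\infty\le\eps E_n(f)$. Applying \eqref{eq:intro} to $\tilde f$ gives $p$ with $\|f-p\|_\infty\le(1+4\eps)E_n(f)$. For singular functions, this may require $N$ to be much larger than $n$. The geometric meshes of Gui and Babu\v{s}ka \cite{gui} avoid that loss.

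\begin{corollary}\label{cor:sing}
Let $f$ be a finite sum of continuous piecewise analytic functions and of functions $|x-\xi|^\alpha g(x)$, where $\xi\in\mathrm{\Omega}$, $\alpha>0$ and $g$ is analytic on $\mathrm{\Omega}$. Let $n\ge1$, $0<\eps<1$ and $L=\log(3n/\eps)$. From $O(L^2)$ values of $f$, one can compute $p\in\mathrm{\Pi}_n$ with
\[
\|f-p\|_\infty\le E_n(f)+\eps
\]
in $O((n+L)L^{16})$ operations. The implied constants depend on $f$, whose singular points are assumed known.
\end{corollary}
\begin{proof}
Around each singular point $\xi$, use bands with the endpoints $\xi$ and $\xi\pm a2^{-j}$, $0\le j\le j_0$, where $a>0$ is small and fixed. Cover the rest of $\mathrm{\Omega}$ by a fixed number of short bands. Since $f$ is H\"older continuous, there is $j_0=O(L)$ such that $f$ is within $\eps/8$ of a constant on each band ending at $\xi$. From every other band, $f$ continues analytically to the Bernstein ellipse of that band with parameter $4$, with a uniform bound. Its interpolant at $O(L)$ Chebyshev points is thus accurate to $\eps/8$.

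We obtain piecewise polynomial data with $O(L)$ bands, size $N=O(L(n+L))$ and $\log\mathrm{\Delta}=O(L)$. Apply Theorem \ref{thm:main} with unit weights and tolerance $\eps/(2\|f\|_\infty+2)$. The resulting error is at most $E_n(f)+\eps/8+\eps/2+\eps/8$. \qed
\end{proof}

For the model functions $|x-\xi|^\alpha$ and $(1\pm x)^\alpha$ studied in \cite{wang}, with $\alpha$ not an integer, $E_n(f)$ decays like a power of $n$ \cite[Chapter~7]{timan}. Replacing $\eps$ by $\eps$ times a constant multiple of that power gives relative accuracy $\eps$ at the same order of cost.

\subsection{Least absolute deviations}
\begin{corollary}\label{cor:l1}
If all bands are points $x_1,\dots,x_N$, then Theorem \ref{thm:main} remains true with $\|f-p\|_\omega$ replaced by $\sum_j\omega_j|f_j-p(x_j)|$.
\end{corollary}
\begin{proof}
In the proof of Theorem \ref{thm:main}, put $\|e\|_\I=\sum_i|e_i|$. Then \eqref{eq:equiv} is trivial, and \eqref{eq:norms} holds with $M=N$ in place of $2r+1$. Make the same replacement in \eqref{eq:apriori}, \eqref{eq:gamma} and \eqref{eq:c3}, with $M+4$ in place of $2r+5$. Replace \eqref{eq:c4} by $\tau_k\ge\tau_{k-1}+|g_k-b_k|$, with $\tau_0=0$, and start from $\tau_k=2k$. For given $b$, the least feasible $\tau_N$ is again $\|g-b\|_\I$. Step 4 goes through with $\tau_k=\sum_{i\le k}|g_i-b_i|$ in the comparison point. \qed
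\end{proof}

\section{Concluding remarks}\label{sec:concl}
The best approximation improves on the Legendre projection by a factor ranging from a constant to $n^{1/2}$ \cite{wang}. We have shown that this gain can always be obtained, to relative accuracy $\eps$, with only a polylogarithmic increase in the number of operations needed to project the same polynomial data. Nearly linear cost persists for singular functions, and for weights and sets on which the classical bases are exponentially ill-conditioned.

Several questions remain open.
\begin{itemize}
\item Our bounds assume exact arithmetic, and the fast polynomial algorithms used in Step 2 are not numerically stable as they stand. Is there a version that needs only polylogarithmic precision? Can the exponent $15$ be reduced enough to compete with the Remez algorithm at practical degrees?

\item Does the Remez algorithm, with a suitable exchange rule and the nodes of Lemma \ref{lem:nodes} as a starting point, have a worst-case bound of the same kind?

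\item Can best rational approximations be computed at nearly linear cost? Their denominators act as unknown weights, so the nodes would have to be updated during the iteration.
\end{itemize}

\end{document}
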